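\documentclass[10pt, a4paper, twoside]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{\bf Definition}
\newtheorem{rem}[thm]{\it Remark}
\newtheorem*{nota*}{\bf Notation and Convention}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Frac}{Frac}

\subjclass[2010]{Primary: 14E08, Secondary: 14F43, 14J45, 14J70, 14M10}
\keywords{Unramified cohomology, stable rationality, complete intersections}
\title[Unramified cohomology of complete intersections]
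{Unramified cohomology of smooth complete intersections of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $d\geq 7$ and $n\geq 7$, we construct a smooth complex hypersurface of degree $d$
and dimension $n$ with non-zero unramified cohomology in some positive degree.
The same holds for complete intersections having an equation of degree at least $7$.
For large $n$ these hypersurfaces are unirational, and their stable irrationality is
detected by an invariant of the hypersurface itself.
We also show that the unramified cohomology of any given variety embeds into that of
smooth hypersurfaces of a fixed degree and every large dimension.
In particular, it can be infinite.
\end{abstract}

\maketitle

\section*{Introduction}

The ground field is $\CC$ unless another one is specified.
Let $X=X_{d_1,\dots,d_s}\subset\PP^{n+s}$ be a smooth complete intersection of dimension $n$.
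It is Fano when $\sum d_i\leq n+s$.
If the degrees are fixed and $n$ grows, then $X$ becomes harder and harder to tell apart
from projective space. For instance, by Harris, Mazur and Pandharipande \cite{HMP},
all smooth hypersurfaces of degree $d$ and dimension $n\geq n(d)$ are unirational.
Which birational invariants still distinguish such a variety from $\PP^n$?

In higher dimensions, non-rationality of complete intersections has been proved in the
following ways.
\begin{itemize}
\item Birational superrigidity, which goes back to Iskovskih and Manin \cite{IM}, applies
to index $1$. It holds for all smooth hypersurfaces of index $1$ with $n\geq3$ by de Fernex
\cite{dF}. Suzuki \cite{Su} proved it for complete intersections of index $1$ under a
numerical condition on the degrees, and Zhuang \cite{Z} whenever $n\geq 10s$.
\item Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} obtained birational invariants from
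quantum cohomology. Like superrigidity, they obstruct rationality rather than stable
rationality.
\item Degeneration applies to very general members. After the work of Koll\'ar \cite{K},
Voisin \cite{V} and Totaro \cite{T1}, Schreieder \cite{Sch} proved stable irrationality of
very general hypersurfaces with $n\geq 3$ and $d\geq\log_2n+2$. Recently Hotchkiss \cite{H}
reached all $d\geq5$, and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} reached
$d=4$, in every dimension.
\end{itemize}

The last three papers rely on the following invariant of Colliot-Th\'el\`ene and Ojanguren
\cite{CTO}, which generalizes that of Artin and Mumford \cite{AM}.

\begin{df}
Let $X$ be a smooth variety over an algebraically closed field $k$ of characteristic
$\neq2$. The {\it unramified cohomology} $H^i_{\nr}(X)$ is the subgroup of the Galois
cohomology group $H^i(k(X),\Z/2)$ consisting of the classes whose residue at every prime
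divisor of $X$ is zero.
\end{df}

For projective $X$ this group is a stable birational invariant. It vanishes for $i>0$ if
$X$ is stably rational, or more generally if $X$ has an integral decomposition of the
diagonal.

In \cite{Sch,H,BBPZ} the non-zero class lives on a very singular special fiber, and no
unramified class is produced on the smooth hypersurfaces. There is a reason to doubt that
such classes exist. For a smooth Fano complete intersection with $n\geq3$, the Lefschetz
hyperplane theorem gives $H^1_{\nr}(X)=H^2_{\nr}(X)=0$. Combined with \cite{CTV}, it gives
$H^3_{\nr}(X)=0$ for $n\geq5$. It also shows that $H^j(X,\Z/2)\to H^j_{\nr}(X)$ is the
zero map for $0<j<n$.

Our main theorem says that they exist nevertheless, in every dimension and with no growth
of the degree.

\begin{thm}\label{mainthm}
Let $d\geq7$. Assume that $n\geq5$ if $d$ is odd and that $n\geq7$ if $d$ is even. Set
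\[
j=\begin{cases}
\lfloor n/2\rfloor+2&\text{if $d$ is odd,}\\
n+1-\lfloor n/3\rfloor&\text{if $d$ is even.}
\end{cases}
\]
Then there is a smooth hypersurface $X\subset\PP^{n+1}_{\CC}$ of degree $d$, defined over
$\Q$, such that $H^j_{\nr}(X)\neq0$. In particular, $X$ is not stably rational.
\end{thm}

Every family of Fano hypersurfaces of degree at least $7$ is covered, and we always have
$0<j<n$. Since decompositions of the diagonal specialize \cite{V}, the theorem also gives
a short proof of Hotchkiss's result for $d\geq7$.

We list some consequences. The first one concerns arbitrary codimension.

\begin{cor}\label{corci}
Let $n\geq7$, and let $d_1,\dots,d_s$ be positive integers with $\max d_i\geq7$. Then some
smooth complete intersection $X=X_{d_1,\dots,d_s}\subset\PP^{n+s}$ satisfies
$H^j_{\nr}(X)\neq0$ for some $0<j<n$.
\end{cor}

Since the degree is bounded, \cite{HMP} applies. We obtain counterexamples to the L\"uroth
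problem in the manner of \cite{AM,CTO} among smooth hypersurfaces.

\begin{cor}
For every $d\geq7$ and all sufficiently large $n$, there is a smooth unirational
hypersurface of degree $d$ and dimension $n$ with non-zero unramified cohomology in some
positive degree.
\end{cor}

Our second theorem shows that these groups can be as large as those of any variety.

\begin{thm}\label{universal}
Let $V$ be a smooth projective variety of dimension $r$, birational to a hypersurface of
degree $\delta$ in $\A^{r+1}$. For all
\[
d\geq2\delta+4r+11\quad\text{and}\quad n\geq2r+9,
\]
there are a smooth hypersurface $X\subset\PP^{n+1}$ of degree $d$ and an integer $j>0$ such
that $H^i_{\nr}(V)$ embeds into $H^{i+j}_{\nr}(X)$ for every $i$.
\end{thm}

\begin{cor}\label{corinf}
There is an integer $d_0$ such that, for all $d\geq d_0$ and $n\geq15$, some smooth
hypersurface of degree $d$ and dimension $n$ has an infinite unramified cohomology group.
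In particular, this happens for smooth unirational hypersurfaces.
\end{cor}

The hypersurfaces that we construct are special. We do not determine the unramified
cohomology of a very general hypersurface, and our construction does not reach degrees
$d\leq6$.

Our equation is $F_1+\tau F_0=0$, and our class is a symbol $\alpha$ in ratios of
coordinates. The form $F_0$ is a sum of squares with monomial coefficients which defines a
smooth hypersurface. By itself, it would kill $\alpha$. The form $F_1$ does not kill
$\alpha$. However, it becomes such a sum of squares on each coordinate hyperplane where
$\alpha$ could ramify, through an identity which changes from one hyperplane to the next.
This keeps the degree bounded. As the two forms use different monomials, the identities
survive along the pencil, whose general member is smooth.

Section $1$ collects the facts that we need on Galois cohomology, Pfister forms and
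specialization. The two forms are constructed in Section $2$, in Proposition \ref{prop}.
The theorems and corollaries are deduced in Section $3$.

\begin{nota*}
All fields have characteristic $\neq2$, and varieties are geometrically integral.
\begin{itemize}
\item For a field or a local ring $A$, we write $H^i(A)$ for the \'etale cohomology of $A$
with coefficients in $\Z/2$.
\item For units $a_1,\dots,a_j$ of $A$, the symbol $(a_1,\dots,a_j)\in H^j(A)$ is the cup
product of their Kummer classes.
\item For a prime divisor $D$ on a smooth variety $X$ over $k$, we write $k(X)_D$ for the
completion of $k(X)$ at $D$.
\item For a set $c$ of homogeneous coordinates, $x_c$ is the product of its elements, with
$x_\emptyset=1$.
\item A homogeneous form is called smooth if it defines a smooth projective hypersurface.
\end{itemize}
\end{nota*}

\section{Preliminaries}

\subsection{Galois cohomology}

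We use the following standard facts. A general reference is \cite{CT1}.

\begin{enumerate}
\item[(G1)] Let $\cO$ be a complete discrete valuation ring with residue field $\kappa$ and
fraction field $L$. Then $H^i(\cO)\cong H^i(\kappa)$, and $H^i(\cO)$ maps isomorphically
onto the kernel of the residue map $H^i(L)\to H^{i-1}(\kappa)$. The residue at a prime
divisor $D\subset X$ factors through $H^i(k(X)_D)$.
\item[(G2)] If $0\neq\beta\in H^i(L)$, then $\beta$ and $(a_1,\dots,a_j)\cup\beta$ are
non-zero over the rational function field $L(a_1,\dots,a_j)$.
\item[(G3)] If $k\subset k'$ are algebraically closed fields and $X$ is a $k$-variety, then
$H^i(k(X))\to H^i(k'(X))$ is injective.
\item[(G4)] (Purity \cite{BO}.) If $X$ is smooth, every class in $H^i_{\nr}(X)$ comes from a
unique class in $H^i(\cO_{X,x})$, for every point $x\in X$. In particular, unramified
classes pull back to unramified classes under dominant morphisms of smooth varieties.
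\end{enumerate}

\begin{lem}\label{lift}
Let $P\in\CC[y_1,\dots,y_l]$ be irreducible, let $U=\{P\neq0\}\subset\A^l$, and let $V$ be a
smooth projective model of $\{P=0\}$. Then $H^i_{\nr}(V)$ embeds into $H^{i+1}_{\nr}(U)$.
\end{lem}

\begin{proof}
The Gersten complex
\[
H^{i+1}(\CC(\A^l))\to\bigoplus_{\operatorname{codim}x=1}H^i(\kappa(x))\to
\bigoplus_{\operatorname{codim}x=2}H^{i-1}(\kappa(x))
\]
of $\A^l$ is exact by homotopy invariance \cite[Proposition 8.6]{R}. A class
$\gamma\in H^i_{\nr}(V)$ has no residue at any divisor on the normalization of $\{P=0\}$.
Placed at the generic point of $\{P=0\}$, it is therefore a cycle in this complex. So it is
the residue of a class which has no other residue on $\A^l$. Choosing such lifts for a basis
of the $\F_2$-vector space $H^i_{\nr}(V)$ gives the embedding.
\end{proof}

\subsection{Pfister forms}

Let $L$ be a field in which $-1$ is a square, and let $a_1,\dots,a_j\in L^\times$. The
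Pfister form $\langle\!\langle a_1,\dots,a_j\rangle\!\rangle$ is the diagonal quadratic form
of rank $2^j$ with coefficients $\prod_{i\in I}a_i$, where $I\subset\{1,\dots,j\}$. We need
only the elementary direction of its relation to symbols.

\begin{prop}[\cite{EL}]\label{pfister}
If $\langle\!\langle a_1,\dots,a_j\rangle\!\rangle$ is isotropic over $L$, then
$(a_1,\dots,a_j)=0$ in $H^j(L)$.
\end{prop}

\subsection{Specialization}

The next lemma is a form of an argument of Gabber \cite[Appendix]{CT2}; see also
\cite[Section 6]{Sch}.

\begin{lem}\label{special}
Let $R$ be a discrete valuation ring with residue field $\kappa$, contained in an
algebraically closed field $k$. Let $\cX$ be an $R$-scheme of finite type such that
$X=\cX_k$ is integral. Let $W$ be a geometrically integral component of the special fiber,
and assume that $\cX$ is smooth over $R$ at the generic point $\eta$ of $W$. If a class
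$\gamma\in H^i(\cO_{\cX,\eta})$ has non-zero image in $H^i(\overline\kappa(W))$, then it has
non-zero image in $H^i(k(X))$.
\end{lem}

\begin{proof}
Suppose that $\gamma$ vanishes over $k(X)$. By (G3) and a limit argument, it vanishes over
the function field of $\cX_L$ for some finite extension $L$ of $\Frac R$. Choose a discrete
valuation ring $R'$ of $L$ dominating $R$. Its residue field $\kappa'$ is finite over
$\kappa$. By smoothness, the local ring of $\cX_{R'}$ at the generic point of $W_{\kappa'}$
is a discrete valuation ring, with residue field $\kappa'(W)$ and with fraction field the
function field of $\cX_L$. Applying (G1) to its completion, we find that $\gamma$ vanishes
over $\kappa'(W)$. This contradicts the assumption.
\end{proof}

\section{Sums of squares with monomial coefficients}

In this section $k$ is an algebraically closed field, and we fix a degree $d$.

Let $\Sigma$ be the set of the $n+2$ homogeneous coordinates of $\PP^{n+1}$. Consider a
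partition
\[
\Sigma=B_0\sqcup B_1\sqcup\dots\sqcup B_m
\]
into non-empty {\it blocks}, with a chosen element $b_i$ in each $B_i$. A coordinate is
called {\it active} if its block has at least two elements. The ratios $x/b_i$, where
$0\leq i\leq m$ and $x\in B_i\setminus\{b_i\}$, are denoted by $a_1,\dots,a_j$. Thus
$j=n+1-m$. We set
\[
K=k(a_1,\dots,a_j),\qquad\alpha=(a_1,\dots,a_j)\in H^j(K).
\]
By (G2), $\alpha\neq0$.

\begin{df}
A subset $c\subset\Sigma$ is {\it admissible} if $|c|\leq d-2$, $|c|\equiv d\pmod2$, and
$|c\cap B_i|$ is even for all $i\geq1$. For a set $\cC$ of admissible subsets, a
{\it $\cC$-form} is a polynomial
\[
\sum_{c\in\cC}x_c\,G_c^2,
\]
where $G_c$ is a form of degree $(d-|c|)/2$, possibly zero.
\end{df}

The main construction is the following.

\begin{prop}\label{prop}
Let $d,n,j$ be as in Theorem \ref{mainthm}. There are a partition of $\Sigma$ as above with
$m=n+1-j$, disjoint sets $\cC_0,\cC_1$ of admissible subsets, and a form $F_1$ of degree $d$
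with integer coefficients, such that the following hold over every $k$.
\begin{enumerate}
\item[$(1)$] A general $\cC_0$-form is smooth.
\item[$(2)$] For every active coordinate $x$, the form $F_1$ is congruent modulo $x$ to a
$\cC_1$-form.
\item[$(3)$] The divisor $\{F_1=0\}$ has a component $W$ of multiplicity one, defined over
the prime field and contained in no coordinate hyperplane, such that $k(W)$ is a purely
transcendental extension of $K$.
\end{enumerate}
\end{prop}

\begin{rem}
The use of Pfister forms to make a symbol unramified is due to \cite{CTO}. Symbols in the
coordinates, and the proof of non-vanishing by specializing to an isotropic quadric, are used
in \cite{Sch}. The telescoping expressions $E_i$ in Step 2 below correspond to the vectors
$z_{i+1}e_i-z_ie_{i+1}$ in Hotchkiss's construction \cite[Section 3]{H}. The additional
points here are the exact identity \eqref{flip} and its compatibility with a smooth summand.
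\end{rem}

\begin{proof}[Proof of Proposition \ref{prop}]
{\it Step 1:} We start with a criterion for smoothness. Given a set $\cC$ of admissible
subsets and $S\subset\Sigma$, put
\[
\mu(S)=\#\{c\in\cC\mid c\subset S\}
+\#\{x\in\Sigma\setminus S\mid x\in c\subset S\cup\{x\}\text{ for some }c\in\cC\}.
\]

\begin{lem}\label{criterion}
If $\mu(S)\geq|S|$ for every non-empty $S\subset\Sigma$, then a general $\cC$-form is smooth.
\end{lem}

\begin{proof}
The points of $\PP^{n+1}$ whose set of non-zero coordinates is $S$ form a torus of dimension
$|S|-1$. Fix such a point $p$. It suffices to show that the tuples $(G_c)$ for which
$F=\sum x_cG_c^2$ is singular at $p$ have codimension at least $|S|$ in the space of all
tuples. We work in an affine chart around $p$. Since $\deg G_c\geq1$, the value and the
differential of each $G_c$ at $p$ can be prescribed arbitrarily.

First consider the tuples with $G_c(p)\neq0$ for a given $c\subset S$. Fix the other forms.
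The equation $F(p)=0$ leaves finitely many possibilities for $G_c(p)$. The equation $dF(p)=0$
then determines $dG_c(p)$, because its coefficient $2x_c(p)G_c(p)$ is non-zero. So the
codimension is at least $n+2\geq|S|$.

It remains to consider the tuples with $G_c(p)=0$ for all $c\subset S$. For these,
$x_cG_c$ vanishes at $p$ for every $c\in\cC$. Hence for $x\notin S$,
\[
\frac{\partial F}{\partial x}(p)
=\sum_{x\in c\subset S\cup\{x\}}x_{c\setminus\{x\}}(p)\,G_c(p)^2 .
\]
The vanishing of the non-empty sums on the right, together with the equations $G_c(p)=0$ for
$c\subset S$, gives $\mu(S)$ non-trivial equations. They involve pairwise disjoint sets of
the variables $G_c(p)$. So the codimension is at least $\mu(S)\geq|S|$.
\end{proof}

\begin{lem}\label{smooth}
Let $d\geq7$, and let $w,z_0\in B_0$ be distinct. In each of the following cases, $\cC_0$
consists of admissible subsets and a general $\cC_0$-form is smooth.
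\begin{enumerate}
\item[(a)] $d$ is odd, $|B_1|=\dots=|B_m|=1$ and $|B_0|\geq m+3$. The set $\cC_0$ consists of
the one-element subsets of $B_0$ and the three-element subsets of $B_0\setminus\{w\}$.
\item[(b)] $d$ is even, $|B_1|=\dots=|B_m|=2$ and $|B_0|\geq5$. The set $\cC_0$ consists of
$\{w,z_0\}$, the two-element subsets of $B_0\setminus\{w\}$, and the unions of zero, one or
two of the blocks $B_1,\dots,B_m$.
\end{enumerate}
\end{lem}

\begin{proof}
Admissibility is clear. We verify the hypothesis of Lemma \ref{criterion}.

(a) Let $\sigma=|S\cap B_0|$. The one-element subsets contribute $|B_0|$ to $\mu(S)$. The set
$(S\cap B_0)\setminus\{w\}$ has at least $\sigma-3$ three-element subsets. Therefore
\[
\mu(S)\geq|B_0|+\sigma-3\geq m+\sigma\geq|S|.
\]

(b) Suppose that $f$ of the blocks $B_1,\dots,B_m$ are contained in $S$, and that $h$ of them
meet $S$ in exactly one element. The unions of blocks contribute at least
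\[
1+f+\binom f2+h=2f+h+\frac{(f-1)(f-2)}2\geq|S\setminus B_0|
\]
to $\mu(S)$, where we count only coordinates $x\notin B_0$. It remains to see that the
two-element subsets of $B_0$ belonging to $\cC_0$ contribute at least $|S\cap B_0|$.

Let $\sigma=|(S\cap B_0)\setminus\{w\}|$. If $\sigma=0$, we need only consider the case
$w\in S$, and then $x=z_0$ contributes $1$. If $\sigma\geq1$, every element of
$B_0\setminus(S\cup\{w\})$ contributes $1$. So the contribution is at least
\[
\binom\sigma2+4-\sigma=\sigma+1+\frac{(\sigma-2)(\sigma-3)}2\geq|S\cap B_0|.\qedhere
\]
\end{proof}

{\it Step 2:} We now choose the partition, a monomial $\pi$, an integer $e$ with
$d=\deg\pi+2e+1$, and monomials $Y_0,\dots,Y_m$ of degree $e-1$. In both cases below we have
$m\geq2$, and we take $b_0=w$ and $b_i=u_i$ for $i\geq1$.

\smallskip
\noindent{\it The case of odd $d$.} Let $m=\lfloor(n-1)/2\rfloor$ and $e=(d-3)/2\geq2$. Put
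$B_i=\{u_i\}$ for $1\leq i\leq m$. Then $B_0$ has $m+3$ or $m+4$ elements. We call $m+3$ of
them $w,w',z_0,\dots,z_m$. If there is one more, we call it $z_{m+1}$; otherwise we set
$z_{m+1}=w$. Define
\[
\pi=ww',\qquad Y_i=w^{e-2}u_{i+1}\quad(0\leq i<m),\qquad Y_m=w^{e-1}.
\]

\noindent{\it The case of even $d$.} Let $m=\lfloor n/3\rfloor$ and $e=(d-2)/2\geq3$. Put
$B_i=\{u_i,v_i\}$ for $1\leq i\leq m$. Then $B_0$ has $m+2$, $m+3$ or $m+4$ elements, and
$|B_0|\geq5$ because $n\geq7$. We call $m+2$ of them $w,z_0,\dots,z_m$. The remaining ones are
called $z_{m+1}$ and $z_{m+2}$, and any of these two names left unused denotes $w$. Define
$\pi=w$ and
\[
Y_0=w^{e-3}u_1^2,\qquad Y_i=w^{e-3}v_iu_{i+1}\quad(0<i<m),\qquad Y_m=w^{e-3}v_mz_{m+2}.
\]

In either case, let $\cC_0$ be as in Lemma \ref{smooth}, so that $(1)$ holds. Let
$\cC_1=\{c_1,\dots,c_m\}$, where $c_i$ is determined by $x_{c_i}=\pi z_i$. These sets are
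admissible, and none of them belongs to $\cC_0$. Put
\begin{gather*}
T_i=z_iz_{i+1}Y_i\quad(0\leq i\leq m),\qquad H=-z_{m+1}Y_m,\\
E_i=z_{i+1}Y_i-z_{i-1}Y_{i-1}\quad(1\leq i\leq m).
\end{gather*}
The forms $E_i$ and $H$ have degree $e$, and $z_iE_i=T_i-T_{i-1}$. We claim that
\begin{equation}\label{flip}
q=\sum_{i=1}^{\nu}z_i(E_i-H)^2+\sum_{i=\nu+1}^{m}z_i(E_i+H)^2+4HT_\nu
\end{equation}
does not depend on $\nu\in\{0,\dots,m\}$. Indeed, the expression for $\nu$ minus the
expression for $\nu-1$ is
\[
-4Hz_\nu E_\nu+4H(T_\nu-T_{\nu-1})=0 .
\]
We define $F_1=\pi q$. It has degree $d$ and integer coefficients.

By construction, every active coordinate $x$ divides $\pi$ or some $T_\nu$. If $x$ divides
$\pi$, then $F_1\equiv0$ modulo $x$. If $x$ divides $T_\nu$, then \eqref{flip} for this $\nu$
gives
\[
F_1\equiv\sum_{i=1}^mx_{c_i}(E_i\pm H)^2\pmod x .
\]
This proves $(2)$.

\medskip
{\it Step 3:} We prove $(3)$. Dehomogenize by setting $w=1$. Then all coordinates in $B_0$ lie
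in $K^\times$, and so do the ratios $v_i/u_i$ when $d$ is even. The ring
\[
\Lambda=K[u_1^{\pm1},\dots,u_m^{\pm1}]
\]
is a localization of the coordinate ring of the open torus of $\PP^{n+1}$.

We claim that the $m$ ratios $Y_i/Y_m$ generate the same multiplicative group as
$u_1,\dots,u_m$ modulo $K^\times$. This is clear for odd $d$. For even $d$, put $u_{m+1}=1$.
Modulo $K^\times$ we have
\[
Y_1/Y_0\equiv u_2/u_1,\qquad Y_i/Y_{i-1}\equiv u_{i+1}/u_{i-1}\quad(2\leq i\leq m).
\]
These elements generate $u_i/u_1$ for all $i\leq m+1$, hence all the $u_i$. The claim follows,
and it shows that
\[
\Lambda=K[(Y_0/Y_m)^{\pm1},\dots,(Y_{m-1}/Y_m)^{\pm1}].
\]

The forms $E_1,\dots,E_m,H$ are obtained from $Y_0,\dots,Y_m$ by an invertible triangular
matrix over $K$. Therefore the functions $\xi_i=(E_i-H)/H$ are algebraically independent over
$K$, and $\Lambda$ is obtained from $K[\xi_1,\dots,\xi_m]$ by inverting polynomials of degree
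one. Since $T_m=-z_mH$, formula \eqref{flip} with $\nu=m$ reads
\[
F_1=\pi H^2\Bigl(\sum_{i=1}^mz_i\xi_i^2-4z_m\Bigr).
\]
The factor $\pi H^2$ is a unit of $\Lambda$. As $m\geq2$, the second factor is irreducible of
degree two, so it is a prime element of $\Lambda$. It determines a component $W$ of
$\{F_1=0\}$ of multiplicity one, which meets the torus and is defined over the prime field.
The field $k(W)$ is the function field of the smooth quadric $\sum z_i\xi_i^2=4z_m$ over $K$.
This quadric has the $K$-point $(0,\dots,0,2)$, so it is rational over $K$.
\end{proof}

\section{Proofs of Theorems \ref{mainthm} and \ref{universal}}

We keep the notation of Section $2$. The following lemma is where the smoothness of $F_0$ and
the disjointness of $\cC_0$ and $\cC_1$ are combined.

\begin{lem}\label{vanish}
Let $n\geq3$, and let $\cC_0,\cC_1$ be disjoint sets of admissible subsets. Let $F_0$ be a
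smooth $\cC_0$-form, $F_1$ a form of degree $d$, and $\tau\in k^\times$. Assume that
$X=\{F_1+\tau F_0=0\}$ is smooth. Let $D\subset X$ be a prime divisor on which $F_1$ coincides
with a $\cC_1$-form. Then the symbol $\alpha$ vanishes in $H^j(k(X)_D)$.
\end{lem}

\begin{proof}
Since $\tau$ is a square, we can write $\tau F_0=\sum_{c\in\cC_0}x_cG_c^2$. By assumption there
are forms $G_c$ for $c\in\cC_1$ such that
\begin{equation}\label{relation}
\sum_{c\in\cC_0\sqcup\cC_1}x_cG_c^2=0\quad\text{on }D.
\end{equation}

We first show that some term of \eqref{relation} is not identically zero on $D$. Otherwise
$x_cG_c$ vanishes on $D$ for all $c\in\cC_0$. Then $F_0$ vanishes on $D$, and so does
$x\,\partial F_0/\partial x$ for every coordinate $x$. At most two coordinates vanish
identically on $D$, because $D$ has codimension two in $\PP^{n+1}$. So all but at most two
partial derivatives of $F_0$ vanish on $D$. As $\dim D\geq2$, the remaining ones have a common
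zero on $D$. This contradicts the smoothness of $F_0$.

Choose a coordinate $\ell$ which is not identically zero on $D$. Consider the diagonal
quadratic form $\varphi$ with coefficients $x_c/\ell^{|c|}$, where $c$ runs over those
elements of $\cC_0\sqcup\cC_1$ for which $x_c$ is not identically zero on $D$. Its
coefficients are units at $D$, and its reduction is isotropic over $k(D)$ by \eqref{relation}
and the previous paragraph. By Hensel's lemma, $\varphi$ is isotropic over $k(X)_D$.

All the integers $|c|$ have the same parity, so $\varphi$ is similar to the form with
coefficients
\[
\frac{x_c}{b_0^{|c|}}
=\prod_{i=1}^m\Bigl(\frac{b_i}{b_0}\Bigr)^{|c\cap B_i|}\cdot
\prod_{i=0}^m\ \prod_{x\in(c\cap B_i)\setminus\{b_i\}}\frac x{b_i}.
\]
The first product is a square. The second is the product of a subset of $a_1,\dots,a_j$. This
subset determines $c$, since the parity of each $|c\cap B_i|$ is prescribed. Hence $\varphi$ is
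similar to a subform of $\langle\!\langle a_1,\dots,a_j\rangle\!\rangle$, and Proposition
\ref{pfister} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Take the data of Proposition \ref{prop}. By $(1)$ there is a smooth $\cC_0$-form $F_0$ with
integer coefficients. Then $F_1+\tau F_0$ is smooth for all but finitely many $\tau\in\CC$. So
we can choose an odd prime $p$ such that
\[
X=\{F_1+pF_0=0\}\subset\PP^{n+1}_{\CC}
\]
is smooth. We show that $\alpha$ defines a non-zero element of $H^j_{\nr}(X)$.

Let $D\subset X$ be a prime divisor. If no active coordinate vanishes identically on $D$, then
$a_1,\dots,a_j$ are units at $D$, and the residue of $\alpha$ is zero. If an active coordinate
vanishes on $D$, then $\alpha$ vanishes over $\CC(X)_D$ by $(2)$ and Lemma \ref{vanish}, and
again the residue is zero. Thus $\alpha\in H^j_{\nr}(X)$.

Let $\cX$ be the hypersurface over $R=\Z_{(p)}$ defined by the same equation. Its special
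fiber is $\{F_1=0\}$. Let $W$ be the component given by $(3)$. It has multiplicity one, so
$\cX$ is smooth over $R$ at its generic point $\eta$. The functions $a_i$ are units at $\eta$,
so $\alpha$ is defined in $H^j(\cO_{\cX,\eta})$. Its image in $H^j(\overline{\F}_p(W))$ is
non-zero by $(3)$ and (G2). By Lemma \ref{special}, $\alpha\neq0$ in $H^j(\CC(X))$.
\end{proof}

\begin{rem}
Let $k$ be an algebraically closed field of odd characteristic $p$ which contains an element
$\tau$ transcendental over $\F_p$. Taking $F_0$ over $\overline{\F}_p$ and
$R=\overline{\F}_p[\tau]_{(\tau)}$, the same proof gives smooth hypersurfaces over $k$ with
$H^j_{\nr}\neq0$, for the same $d$, $n$ and $j$.
\end{rem}

\begin{proof}[Proof of Corollary \ref{corci}]
We may assume that $s\geq2$ and $d_s\geq7$. Let $X_0=\{F=0\}\subset\PP^{n+1}$ be the
hypersurface of degree $d_s$ constructed above. Add coordinates $t_1,\dots,t_{s-1}$. In
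$\PP^{n+s}$, the equation $F=0$ defines a cone over $X_0$ with vertex $\PP^{s-2}$. By Bertini's
theorem, there are forms $g_1,\dots,g_{s-1}$ over $\Q$ of degrees $d_1,\dots,d_{s-1}$ which cut
out on this cone a smooth complete intersection disjoint from the vertex. These conditions are
open. So for transcendental $\tau\in\CC$, they also hold for
\[
X=\{F=0,\ w^{d_i-1}t_i+\tau g_i=0\ \ (1\leq i<s)\}.
\]
The projection $X\to X_0$ is a finite surjective morphism, and the pull-back of $\alpha$ is
unramified by (G4).

Regard the same equations over $R=\overline\Q[\tau]_{(\tau)}$. On the open set $w\neq0$, the
special fiber coincides as a scheme with $X_0=\{F=t_1=\dots=t_{s-1}=0\}$. Since $\alpha$ is
non-zero on $X_0$, it is non-zero on $X$ by Lemma \ref{special}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
Put $l=r+1$. Let $P\in\CC[y_1,\dots,y_l]$ be an irreducible polynomial of degree $\delta$ with
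$\{P=0\}$ birational to $V$, and let $U=\{P\neq0\}$. By Lemma \ref{lift}, it suffices to embed
$H^*_{\nr}(U)$ into $H^*_{\nr}(X)$ with a shift of degree.

Set $d'=d-2\delta-4l$ and $n'=n-2l$. Both are at least $7$. Take the partition, the set $\cC_1$,
the form $F_1$ and the component $W$ constructed in the proof of Proposition \ref{prop} for
$(d',n')$. We add $2l$ coordinates $s_1,t_1,\dots,s_l,t_l$ and extend the partition as follows.
\begin{itemize}
\item If $d$ is odd, we put each $s_i$ into $B_0$ and make each $\{t_i\}$ a new block.
\item If $d$ is even, we make each $\{s_i,t_i\}$ a new block, with chosen element $t_i$.
\end{itemize}
The extended partition still satisfies the hypotheses of Lemma \ref{smooth}. Let $\cC_0$ be the
set attached to it there; it is disjoint from $\cC_1$. Choose a smooth $\cC_0$-form $F_0$ of
degree $d$ over $\CC$. From now on, $K$ and $\alpha$ refer to the extended partition, over
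$\CC$. Define
\[
M=w^{\delta}P(t_1/w,\dots,t_l/w)\prod_{i=1}^ls_it_i .
\]
Then $M^2F_1$ has degree $d$. Let $k$ be an algebraic closure of the rational function field
$\CC(\tau)$. The hypersurface
\[
X=\{M^2F_1+\tau F_0=0\}\subset\PP^{n+1}_k
\]
is smooth, since $F_0$ is. Put $y_i=t_i/w$. For $\beta\in H^i_{\nr}(U)$, consider the class
$\alpha\cup\beta$ over $k(X)$.

We show that it is unramified. Let $D\subset X$ be a prime divisor. Suppose first that $M$ or
an active coordinate vanishes on $D$. All new coordinates divide $M$. So either $M$ vanishes on
$D$, or Proposition \ref{prop} $(2)$ applies. In both cases $M^2F_1$ coincides on $D$ with a
$\cC_1$-form. By Lemma \ref{vanish}, $\alpha$ vanishes over $k(X)_D$, and so does
$\alpha\cup\beta$. For every other $D$, the entries of $\alpha$ are units at $D$, and
$(y_1,\dots,y_l)$ defines a morphism $\operatorname{Spec}\cO_{X,D}\to U$. By (G4), both
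$\alpha$ and $\beta$ come from $H^*(\cO_{X,D})$. So the residue is zero in all cases.

Now let $\beta\neq0$. Consider the model of $X$ over $R=\CC[\tau]_{(\tau)}$. The cone
$W'\subset\PP^{n+1}$ over $W$ is a component of multiplicity one of its special fiber. By
Proposition \ref{prop} $(3)$, the functions $y_1,\dots,y_l$ on $W'$ are algebraically
independent over $K$, and $\CC(W')$ is purely transcendental over $K(y_1,\dots,y_l)$. Hence
$\alpha\cup\beta$ is defined over the local ring of the model at the generic point of $W'$, and
it is non-zero over $\CC(W')$ by (G2). By Lemma \ref{special}, it is non-zero over $k(X)$.

Thus $\beta\mapsto\alpha\cup\beta$ embeds $H^*_{\nr}(U)$ into $H^*_{\nr}(X)$. Finally, $k$ is
isomorphic to $\CC$ as an abstract field. Such an isomorphism turns $X$ into a smooth complex
hypersurface. It does not change the underlying scheme, so it does not change the unramified
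cohomology.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corinf}]
Let $V$ be a very general principally polarized abelian threefold. Totaro \cite{T2} proved that
$\CH^2(V)/2$ is infinite. The Bloch--Ogus spectral sequence \cite{BO} gives an exact sequence
\[
H^3_{\nr}(V)\to\CH^2(V)/2\to H^4(V,\Z/2),
\]
whose last term is finite. So $H^3_{\nr}(V)$ is infinite, and Theorem \ref{universal} with
$r=3$ gives the first assertion. The second follows from \cite{HMP} by fixing $d$ and taking
$n$ large.
\end{proof}

\end{document}
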